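\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\tra}{\operatorname{Tr}}
\newcommand{\li}{\operatorname{li}}
\def\qed{\hfill$\square$}

\begin{document}
\title[Prime geodesics in mean square]
{Trace formula and prime geodesics in mean square on hyperbolic surfaces of finite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent For every cofinite Fuchsian group we prove that the remainder in the
prime geodesic theorem is $O(x^{2/3-\eta})$ in mean square, with an absolute
$\eta>0$. The exponent $2/3$ is the one given by the Selberg trace formula, and
earlier improvements required arithmetic. At the critical frequency we write the
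sum over closed geodesics as the trace of a product of four operators, which we
estimate in Schatten classes.
\end{abstract}
\maketitle

\section{Introduction}

We show in this paper that, on every hyperbolic surface of finite area, the
remainder in the prime geodesic theorem is smaller in mean square, by a fixed
power, than the bound given by the Selberg trace formula. No arithmetic hypothesis
is made.

Our use of the trace formula resembles the way Guillarmou and Naud \cite{GN} count closed geodesics
on convex co-compact manifolds. They test a trace formula against a smoothed
cutoff, bound the spectral side by counting resonances, and dispose of the finer
scales by the positivity of the geometric side. The exponent is set by the
frequency at which these two estimates meet. For the mean square problem in finite
area, and geodesics of length about $\log x$, they meet at frequency $x^{1/3}$. We
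prove that neither is sharp there.\\

We begin with some notation. Let $\Gamma\subset G={\rm PSL}_2(\rr)$ be a cofinite
Fuchsian group, possibly with torsion, and let $X=\Gamma\backslash\hh^2$. Write
$\mc{P}$ for the set of primitive hyperbolic conjugacy classes, $l(\gamma)$ for
the length of the closed geodesic attached to $\gamma$, and
$s_j(1-s_j)=\frac14+r_j^2$ for the eigenvalues of the Laplacian. We put
\[N(\ell):=\#\{\gamma\in\mc{P};\ l(\gamma)\leq \ell\},\quad
\Psi(x):=\sum_{\substack{\gamma\in\mc{P},\,m\geq1\\ e^{ml(\gamma)}\leq x}}l(\gamma),\quad
E(x):=\Psi(x)-\sum_{\frac12<s_j\leq1}\frac{x^{s_j}}{s_j}.\]
Fix $0\leq\omega\in C_0^\infty(\rr)$ supported in $[-\eps_1,\eps_1]$, where
$\eps_1$ is a small absolute constant. For $x=e^L$ large, consider the positive
measure
\[\mu:=\sum_{\gamma\in\mc{P}}\sum_{m\geq1}l(\gamma)\,\omega(ml(\gamma)-L)\,\delta_{ml(\gamma)}
\quad\textrm{and}\quad S(t):=\int e^{itu}d\mu(u).\]
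Throughout the paper,
\[\kappa:=\frac1{1000}\ \textrm{ if }X\textrm{ is compact},\qquad
\kappa:=\frac1{17000}\ \textrm{ otherwise}.\]
Our main estimate is the following.

\begin{theo}\label{expsum}
For $x^{\frac13-\frac1{3000}}\leq T\leq x^{\frac13+\frac1{3000}}$ we have
\[\int_T^{2T}|S(t)|^2dt=O\big(x^{-\kappa}(x^2+xT^3)\big).\]
\end{theo}

\textsl{Remark}: by the trace formula, $x^{-1/2}S(t)$ is essentially the trace of
the wave group at time $\log x$, restricted to a unit window of frequencies around
$t$. Putting absolute values in the spectral sum gives $O(xT^3)$ for the integral.
Thus the theorem exhibits cancellation in the wave trace at time $3\log T$.\\

For the counting functions we deduce the next result.

\begin{theo}\label{pgt}
For every cofinite Fuchsian group we have, as $Y\to+\infty$,
\[\frac1Y\int_Y^{2Y}|E(x)|^2dx=O\big(Y^{\frac43-\frac\kappa3}\big).\]
Moreover, for $\ell\geq1$ outside a set of finite Lebesgue measure,
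\[N(\ell)=\sum_{\frac12<s_j\leq1}\li(e^{s_j\ell})+O\big(e^{(\frac23-\frac\kappa6)\ell}\big).\]
\end{theo}

\textsl{Remarks}. The classical pointwise bound is $E(x)=O(x^{3/4})$, see Randol
\cite{Ra} and \cite[Th. 10.5]{Iw2}, and the expected exponent is $\frac12+\eps$.
Asymptotics outside an exceptional set were studied by Koyama \cite{Ko} and
Avdispahi\'c \cite{Av}. The closest result to ours is due to Cherubini and
Guerreiro \cite{CG}, who obtained the exponent $\frac43$ in the mean square for all
cofinite groups. To our knowledge it has been lowered only by arithmetic methods.
For the modular group, the Kuznetsov formula gives $\frac54+\eps$ in \cite{CG} and
$\frac76+\eps$ in the work of Balog, Bir\'o, Harcos and Maga \cite{BBHM}. The
pointwise improvements of Iwaniec \cite{Iw1}, Luo--Sarnak \cite{LS},
Soundararajan--Young \cite{SY} and Acosta Reche \cite{AR} are arithmetic as well.
Theorem \ref{pgt} shows that $\frac43$ is not optimal for any cofinite group. The
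saving is small and we have not optimized it. Our method does not improve the
pointwise exponent $\frac34$, which would require cancellation at time $4\log T$.\\

To prove Theorem \ref{expsum} we cut each closed geodesic into four arcs. Then
$S(t)$ becomes a trace $\tra(D_1KD_3K')$, where $K,K'$ are oscillatory integral
operators and $D_1,D_3$ carry the unknown lengths of two of the arcs. After a
localization $K'$ has small rank, and H\"older's inequality reduces the problem to
the fourth Schatten norm of pieces of $K$, from which $D_1$ and $D_3$ have
disappeared. The cutoffs defining these pieces do not depend on $t$, and averaging
in $t$ produces the saving.

Several ingredients are borrowed. The flow boxes go back to Margulis \cite{Ma},
and the use of oscillatory kernels to encode sums over periodic orbits to
Bogomolny \cite{Bo}. Kernels like ours appear in the fractal uncertainty principle
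of Dyatlov--Zahl \cite{DZ}, and the splitting of group elements at a scale set by
the frequency in Bourgain--Dyatlov \cite{BD}. The fourth Schatten norm is a form of
the out-of-time-order correlator of Larkin--Ovchinnikov \cite{LO}. At high
frequencies we use the majorant principle \cite[Ch. 7]{Mo}.

\section{Exponential sums over the length spectrum}

We write $A\lesssim B$ for $|A|\leq CB$, with $C$ depending only on $\Gamma$ and on
fixed cutoff functions. For operators, $\|\cdot\|$ is the operator norm and
$\|\cdot\|_p$ the Schatten norm.

\subsection{The trace formula}
Let $d\mu^0:=\omega(u-L)\sum_{s_j>1/2}e^{s_ju}du$ and $S^0(t):=\int e^{itu}d\mu^0$.
Clearly $S^0(t)\lesssim x(1+|t|)^{-4}$.

\begin{lem}\label{trace}
For $t\in\rr$ we have $S(t)-S^0(t)\lesssim x^{1/2}(1+|t|)$. In particular $\mu$
has mass $O(x)$.
\end{lem}
\textsl{Proof}: we apply the Selberg trace formula \cite[Th. 10.2]{Iw2} to
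\[g(u)=2\sinh(|u|/2)\,\omega(|u|-L)e^{it|u|},\qquad h(r)=\int g(u)e^{iru}du.\]
The hyperbolic terms add up to $S(t)$, and the eigenvalues below $\frac14$
contribute $S^0(t)+O(x^{1/2})$. For real $r$ we have
$h(r)\lesssim x^{1/2}\sum_\pm(1+|t\pm r|)^{-4}$. The identity, elliptic and
parabolic terms are multiples of $h(0)$ and $g(0)=0$, or integrals of $h$ against
functions which are $O(1+|r|)$. Finally, if $\varphi$ is the scattering
determinant, Weyl's law with remainder and the lower bound for
$-\varphi'/\varphi$ give (see \cite[Ch. 11]{Iw2})
\[\#\{j;\ r_j\in[k,k+1]\}+\int_k^{k+1}\Big|\frac{\varphi'}{\varphi}\Big(\frac12+ir\Big)\Big|dr
\lesssim 1+|k|.\]
Hence all the remaining terms are $O(x^{1/2}(1+|t|))$.
\qed\\

\subsection{Cutting a closed geodesic into four arcs}
For the rest of this section $T$ is as in Theorem \ref{expsum}, and
\[\rho:=x^{-1/500},\qquad Z:=\frac{x}{T^3\rho^2},\qquad
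(Z_1,Z_2,Z_3,Z_4):=(T,Z,T,T\rho^2).\]
Then $Z_1Z_2Z_3Z_4=x$ and
\begin{equation}\label{rangeZ}
\rho^{-3/2}\leq Z\leq\rho^{-5/2}.
\end{equation}
We identify $G$ with the unit tangent bundle of $\hh^2$ and set
\[a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\quad
n_\eta=\begin{pmatrix}1&\eta\\0&1\end{pmatrix},\quad
\bar n_\xi=\begin{pmatrix}1&0\\\xi&1\end{pmatrix}.\]
Let $\mc{N}$ (resp. $\mc{N}'$) be the set of real $2\times2$ matrices whose entries
are within $\eps_0$ (resp. $10\eps_0$) of those of ${\rm diag}(1,0)$. We fix
$\eps_0$ so small that a product of four matrices of $\mc{N}'$ has one eigenvalue
near $1$ and one near $0$, and that for $A\in\mc{N}'$ and $|\xi|,|\eta|\leq2$
\[q_A(\xi,\eta):=(1,\xi)A(1,\eta)^{\top}\in[1/2,2].\]
We use the notation $q_A$ for any matrix, and write $\Lambda(A)$ for the largest
eigenvalue.

If $g\in{\rm SL}_2(\rr)\cap Z_k^{1/2}\mc{N}$, put $\tilde g=Z_k^{-1/2}g$ and
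\[g^+=\frac{g_{21}}{g_{11}},\qquad g^-=\frac{g_{12}}{g_{11}},\qquad
g[\eta]=\frac{g_{21}+g_{22}\eta}{g_{11}+g_{12}\eta}.\]
Then $g=\bar n_{g^+}a_{2\log g_{11}}n_{g^-}$, and for $|\eta|\leq1$
\begin{equation}\label{mobius}
|g[\eta]-g^+|\leq 2/Z_k,\qquad \pl_\eta g[\eta]\asymp 1/Z_k.
\end{equation}
Transposition exchanges $g^+$ and $g^-$.

Let $\mc{F}$ be a fundamental domain for $\Gamma\backslash G$, which has finite
volume. For $h=(h_0,\dots,h_3)\in\mc{F}^4$ and $h_4:=h_0$, define
\[\mc{G}_k(h):=\{g\in{\rm SL}_2(\rr)\cap Z_k^{1/2}\mc{N};\ \pm g\in h_{k-1}^{-1}\Gamma h_k\},
\quad k=1,\dots,4.\]

\begin{lem}\label{cut}
There is $0\leq W\in C^\infty((\mc{N}')^4)$, independent of $x$ and $T$, such that
\begin{equation}\label{mucut}
\mu=\int_{\mc{F}^4}\sum_{g_k\in\mc{G}_k(h)}W(\tilde g_1,\dots,\tilde g_4)\,
\delta_{2\log\Lambda(g_1g_2g_3g_4)}\,dh.
\end{equation}
\end{lem}
\textsl{Proof}: take $0\leq\chi\in C_0^\infty(G)$ supported in a small
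neighbourhood $U$ of the identity and normalized so that
\begin{equation}\label{unity}
\int_{\mc{F}}\sum_{\alpha\in\Gamma}\chi(h^{-1}\alpha^{-1}v)\,dh=1,\qquad v\in G.
\end{equation}
For each hyperbolic $\gamma\in\Gamma$ choose $v_\gamma\in G$ with
$\gamma v_\gamma=v_\gamma a_{l(\gamma)}$. The centralizer of $\gamma$ is generated
by a primitive element, so unfolding \eqref{unity} along the closed geodesics gives
\[\mu=\sum_{\gamma\ {\rm hyperbolic}}\omega(l(\gamma)-L)\,\delta_{l(\gamma)}
\int_{\mc{F}}\int_\rr\chi(h_0^{-1}v_\gamma a_s)\,ds\,dh_0.\]
Let $L_0=0$ and $L_k=\log(Z_1\cdots Z_k)$. We insert \eqref{unity} at the points
$v_\gamma a_{s+L_k}$, $k=1,2,3$, with variables $\alpha_k,h_k$. With $\alpha_0=1$
and $\alpha_4=\gamma$, set
\[v_k=h_k^{-1}\alpha_k^{-1}v_\gamma a_{s+L_k}\ \ (0\leq k\leq3),\qquad
g_k=h_{k-1}^{-1}\alpha_{k-1}^{-1}\alpha_kh_k\ \ (1\leq k\leq4).\]
The weight of $(\alpha_1,\alpha_2,\alpha_3,\gamma)$ is
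$\omega(l(\gamma)-L)\int\prod_k\chi(v_k)ds$, and
\begin{equation}\label{chain}
g_kv_k=v_{k-1}a_{\log Z_k}\ \ (k\leq3),\qquad g_4v_0=v_3a_{\log Z_4+l(\gamma)-L}.
\end{equation}
If $U$ and $\eps_1$ are small and $x$ is large, the weight therefore vanishes
unless each $g_k$ has a representative in $\mc{G}_k(h)$. Conversely, every such
quadruple comes from a hyperbolic $\gamma$, with
$l(\gamma)=2\log\Lambda(g_1g_2g_3g_4)$.

It remains to express the weight in terms of $A_k=\tilde g_k$. The columns of $v_k$
are eigenvectors of $A_{k+1}\cdots A_{k+4}$ (indices mod $4$). So
\[v_k=P_ka_{\sigma_k},\qquad
P_k=(1-\xi_k\zeta_k)^{-1/2}\begin{pmatrix}1&\zeta_k\\\xi_k&1\end{pmatrix},\]
where $\xi_k,\zeta_k$ are small smooth functions of $A\in(\mc{N}')^4$. The upper
left entry in \eqref{chain} gives
$\sigma_k-\sigma_{k-1}=2\log\big((P_{k-1})_{11}/(A_kP_k)_{11}\big)$, which is also
smooth in $A$. Thus we can take
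\[W(A)=\omega\big(2\log\Lambda(A_1A_2A_3A_4)\big)\int_\rr\prod_{k=0}^3\chi(P_ka_{\sigma_k})\,d\sigma_0.\]
\qed\\

We call a family $\mc{G}_k\subset{\rm SL}_2(\rr)\cap Z_k^{1/2}\mc{N}$
\emph{separated} if any two distinct elements $g,g'$ satisfy
\begin{equation}\label{sep1}
|g^+-g'^+|>1/Z_k,\qquad |g^--g'^-|>1/Z_k,
\end{equation}
and, in addition,
\begin{equation}\label{sep2}
\begin{array}{ll}
|g^+-g'^+|\leq\rho\ \Longrightarrow\ |g^--g'^-|>1/(T\rho)&\textrm{ when }k=1,\\[2pt]
|g^--g'^-|\leq\rho\ \Longrightarrow\ |g^+-g'^+|>1/(T\rho)&\textrm{ when }k=3.
\end{array}
\end{equation}
Such a family has $O(Z_k)$ elements.

We need a height function on $G$. If $X$ is compact we set $y=1$. Otherwise $y(v)$
is the maximum of $1$ and of the numbers
${\rm Im}(\sigma_{\mathfrak a}^{-1}\gamma v\cdot i)$, where $\gamma\in\Gamma$ and
$\sigma_{\mathfrak a}$ runs over the scaling matrices of the cusps. If $\mc{C}$ is
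a fixed compact subset of $G$, then $y(vc)\asymp y(v)$ for $c\in\mc{C}$. Since
$O(y(v))$ elements of $\Gamma$ move $v\cdot i$ by a bounded distance, we also have
\begin{equation}\label{count}
\#(\Gamma\cap u\,\mc{C}u'^{-1})\lesssim\min(y(u),y(u')).
\end{equation}
Given $H\geq1$, we call a term of \eqref{mucut} \emph{bad} if one of the six points
\begin{equation}\label{six}
h_0,\ h_1,\ h_2,\ h_3,\quad h_0\bar n_{g_1^+}a_{\log(1/\rho)},\quad
h_3n_{-g_3^-}a_{-\log(1/\rho)}
\end{equation}
has height $>H$. This splits $\mu$ as a sum $\mu'+\mu''$ of positive measures,
where $\mu''$ collects the bad terms. If $X$ is compact, $\mu''=0$.

\begin{lem}\label{split}
For each $h$, the terms of $\mu'$ are indexed by a product of four sets, each of
which is a union of $O(H)$ separated families. The mass of $\mu''$ is $O(x/H)$.
\end{lem}
\textsl{Proof}: the product structure is clear from \eqref{six}. Let
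$\rho_1,\rho_2\leq1$ with $\rho_1\rho_2=1/Z_k$, and let $g,g'\in\mc{G}_k(h)$ satisfy
$|g^+-g'^+|\leq\rho_1$ and $|g^--g'^-|\leq\rho_2$. Then
\[g'=\bar n_{g^+}a_{\log(1/\rho_1)}\cdot c\cdot a_{\log(1/\rho_2)}n_{g^-},\quad
c=\bar n_{(g'^+-g^+)/\rho_1}\,a_{2\log\tilde g'_{11}}\,n_{(g'^--g^-)/\rho_2},\]
and $c$ stays in a fixed compact set. By \eqref{count}, for given $g$ the number of
such $g'$ is at most a constant times
\[\min\big(y(h_{k-1}\bar n_{g^+}a_{\log(1/\rho_1)}),\ y(h_kn_{-g^-}a_{-\log(1/\rho_2)})\big).\]
If $g$ occurs in $\mu'$, this is $O(H)$ when $\rho_1=1$ or $\rho_2=1$, when $k=1$
and $\rho_1=\rho$, and when $k=3$ and $\rho_2=\rho$. So $g$ violates \eqref{sep1}
or \eqref{sep2} with $O(H)$ other elements, and a greedy colouring proves the first
claim.

For the second claim we go back to the proof of Lemma \ref{cut}. By \eqref{chain}
and \eqref{mobius} we have $\xi_0=g_1[\xi_1]=g_1^++O(1/T)$ and, by transposition,
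$\zeta_3=-g_3^-+O(1/T)$. So, when all $v_k$ are in $U$, the points \eqref{six} lie
modulo $\Gamma$ at bounded distance from the points $v_\gamma a_{s+\sigma}$ with
\[\sigma=0,\ L_1,\ L_2,\ L_3,\ \log(1/\rho),\ L_3-\log(1/\rho).\]
Folding back, the mass of $\mu''$ is at most a constant times the total time spent
at height $>cH$ by the closed geodesics of length $L+O(1)$, for some $c>0$. We may
assume that $H$ is large, and consider one cusp, placed at $\infty$, with
stabilizer $\Gamma_\infty$ generated by $z\mapsto z+1$. The time in question is
bounded by the sum, over $\Gamma_\infty$-conjugacy classes of $\gamma$ with
$|\tra\gamma|\asymp x^{1/2}$, of the length of the part of the axis above height
$cH$. The axis is a half-circle of radius $\asymp x^{1/2}/|\gamma_{21}|$. If this
radius is $\asymp2^jH$, the length is $O(1+j)$.

There are $O(B^2)$ double cosets $\Gamma_\infty\gamma\Gamma_\infty$ with
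$0<|\gamma_{21}|\leq B$, by \cite[Prop. 2.8]{Iw2}. Each contains
$O(1+x^{1/2}/|\gamma_{21}|)$ of our classes, because their traces run through a
progression of step $|\gamma_{21}|$. Hence $O(2^{-j}x/H)$ classes have radius
$\asymp 2^jH$, and we conclude by summing over $j\geq0$.
\qed\\

The group plays no role in the next statement, which is the core of the paper.

\begin{prop}\label{core}
Let $\mc{G}_1,\dots,\mc{G}_4$ be separated families and $W\in C^\infty((\mc{N}')^4)$.
Then, with a constant depending only on $W$,
\[\int_T^{2T}\Big|\sum_{g_k\in\mc{G}_k}W(\tilde g_1,\dots,\tilde g_4)\,
\Lambda(g_1g_2g_3g_4)^{2it}\Big|^2dt\lesssim\rho^{1/2}xT^3.\]
\end{prop}

\subsection{Oscillatory integral operators}
Fix $\alpha\in C_0^\infty((-1,1))$ with $0\leq\alpha\leq1$ and $\alpha=1$ on
$[-\frac12,\frac12]$. For $T/4\leq t\leq4T$, let $K_g=K_g(t)$ be the operator on
$L^2(\rr)$ with kernel
\[\alpha(\xi)\alpha(\eta)\,q_g(\xi,\eta)^{2it}.\]
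Given separated families, and numbers $|c_g|\leq1$ \emph{independent of $t$}, we set
\begin{equation}\label{defK}
K=\sum_{g\in\mc{G}_2}c_gK_g,\qquad K'=\sum_{g\in\mc{G}_4}c_gK_g.
\end{equation}

\begin{lem}\label{norms}
We have $\|K\|\lesssim(Z/T)^{1/2}$ and $\|K\|_2\lesssim Z^{1/2}$. If
$I,J\subset[-1,1]$ are intervals of length $O(\rho)$, then
\[\|1_JK'1_I\|_{4/3}\lesssim T^{3/4}\rho^{5/2}.\]
\end{lem}
\textsl{Proof}: let $g,g'\in\mc{G}_k$ with $k=2$ or $4$, so that $Z_k\leq T$. Since
\[q_g(\xi,\eta)=(g_{11}+g_{12}\eta)(1+\xi g[\eta]),\]
integration by parts in $\xi$ shows that the kernel of $K_g^*K_{g'}$ is
$O((1+T|g[\eta]-g'[\eta']|)^{-6})$. By \eqref{mobius} and Schur's test,
\[\|K_g^*K_{g'}\|\lesssim\frac{Z_k}{T}(1+Z_k|g^+-g'^+|)^{-4},\qquad
\tra(K_g^*K_{g'})\lesssim(1+Z_k|g^+-g'^+|)^{-4}.\]
Transposing, we get the first bound for $K_gK_{g'}^*$ with $g^-,g'^-$ in place of
$g^+,g'^+$. By \eqref{sep1} and the Cotlar--Stein lemma,
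$\|K\|\lesssim(Z/T)^{1/2}$ and $\|K'\|\lesssim\rho$. Summing the traces gives
$\|K\|_2^2\lesssim Z$.

For $g\in\mc{G}_4$ we write
\[q_g(\xi,\eta)=g_{11}(1+g^+\xi)(1+g^-\eta)
\Big(1+\frac{g_{11}^{-2}\,\xi\eta}{(1+g^+\xi)(1+g^-\eta)}\Big).\]
As $t/g_{11}^2\asymp\rho^{-2}$, the last factor contributes a phase
$\rho^{-2}\phi(\xi,\eta)$, where $\phi$ has bounded derivatives of all orders. Fix
$(\xi_0,\eta_0)\in J\times I$. Up to bounded factors depending on one variable, the
kernel of $1_JK_g1_I$ is
\[\exp\Big(i\rho^{-2}\int_{\xi_0}^\xi\int_{\eta_0}^\eta\pl_1\pl_2\phi\Big).\]
This is a function of $((\xi-\xi_0)/\rho,(\eta-\eta_0)/\rho)$ with bounded
derivatives. Expanding it in a Fourier series gives $\|1_JK_g1_I\|_1\lesssim\rho$,
hence $\|1_JK'1_I\|_1\lesssim T\rho^3$. The inequality
$\|\cdot\|_{4/3}\leq\|\cdot\|_1^{3/4}\|\cdot\|^{1/4}$ ends the proof.
\qed\\

\subsection{The fourth Schatten norm}
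Fix $0\leq\psi\in C_0^\infty((\frac12,3))$ with $\psi=1$ on $[1,2]$, and write
$\langle F\rangle:=T^{-1}\int\psi(t/T)F(t)dt$. The saving comes from the following
lemma.

\begin{lem}\label{gain}
Let $b,p$ be functions independent of $t$, with $L^2$ and $L^\infty$ norms $O(1)$,
whose Fourier transforms vanish on $[-T\rho,T\rho]$. For any four elements
$g_1,\dots,g_4$ of $\mc{G}_2$,
\[\big\langle\tra(bK_{g_1}pK_{g_2}^*bK_{g_3}pK_{g_4}^*)\big\rangle\lesssim\rho^{11}Z/T.\]
\end{lem}
\textsl{Proof}: write $z=(\xi,\eta)$, $z'=(\xi',\eta')$, $q_i=q_{g_i}$,
$\mathbf{a}=\alpha\otimes\alpha$ and $f=\mathbf{a}\cdot(b\otimes p)$. The trace
equals $B_t(f,f)$, where
\[B_t(f,f')=\iint\mathbf{a}(z)\mathbf{a}(z')f(z)f'(z')e^{2it\Phi(z,z')}dzdz',\quad
e^{\Phi}=\frac{q_1(\xi,\eta)\,q_3(\xi',\eta')}{q_2(\xi',\eta)\,q_4(\xi,\eta')}.\]
The derivatives of $\Phi$ are bounded on $[-2,2]^4$. The factors $q_1^{2it}$ and
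$q_3^{2it}$ are unimodular functions of $z$ and of $z'$. The other two form the
kernel of a tensor product of operators with norms $\|K_{g_2}\|$ and
$\|K_{g_4}\|$. So Lemma \ref{norms}, applied to single elements, gives for
$T/4\leq t\leq4T$
\begin{equation}\label{bilinear}
B_t(f,f')\lesssim(Z/T)\|f\|_{L^2}\|f'\|_{L^2}.
\end{equation}

\emph{Step 1: localization.} Put $\theta:=\rho^{75}=x^{-3/20}$, and note that
$\theta^2T\geq x^{1/40}$. Take $\beta\in C_0^\infty((-1,1))$ equal to $1$ near $0$,
and let $B_t^\theta$ be the form $B_t$ with the additional factor
$\beta(\Phi/\theta)$. Since $f$ does not depend on $t$, integration by parts in $t$
gives
\[\langle B_t(f,f)\rangle=\langle B_t^\theta(f,f)\rangle+O(x^{-\infty}).\]
Moreover $B_t^\theta=\frac1{2\pi}\int\hat\beta(s)B_{t+s/2\theta}\,ds$, and the range
$|s|>\theta T/2$ is negligible. Hence $B_t^\theta$ satisfies \eqref{bilinear} for
$T/2\leq t\leq3T$.

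Let $(\chi_k)$ be a smooth partition of unity at scale $\theta$ on $[-1,1]^2$. Take
$\tilde\chi_k$, also smooth at scale $\theta$, equal to $1$ on the support of
$\chi_k$ and supported in discs $Q_k$ of radius $O(\theta)$ and centre $z_k$, with
bounded overlap. Set $f_k=\chi_kf$. Let $\Omega_{k,t}$ be the set of $\nu\in\rr^2$
for which there are $z\in Q_k$ and $z'\in[-1,1]^2$ with
\begin{equation}\label{active}
|\Phi(z,z')|\leq\theta,\qquad|\nu+2t\nabla_z\Phi(z,z')|\leq\theta T.
\end{equation}
If $\nu\notin\Omega_{k,t}$, the phase of
\[\int\tilde\chi_k\,\mathbf{a}\,\beta(\Phi/\theta)\,e^{i\nu\cdot z+2it\Phi}dz\]
has gradient larger than $\theta T$ on the support of the amplitude, and comparable
to $|\nu|$ if $|\nu|/T$ is large. Each integration by parts gains at least a factor
$\theta^2T$, so this integral is $O(x^{-\infty}(1+|\nu|)^{-3})$ uniformly in $z'$.
We may therefore replace the first argument $f=\sum\tilde\chi_kf_k$ of $B_t^\theta$
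by $\sum\tilde\chi_k1_{\Omega_{k,t}}(D)f_k$. By \eqref{bilinear} and the
Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{goal}
\sum_k\int|\hat f_k(\nu)|^2\,\big\langle1_{\Omega_{k,t}}(\nu)\big\rangle\,d\nu\lesssim\rho^{22}.
\end{equation}

\emph{Step 2: an algebraic identity.} Let $(u,v)=\nabla_z\Phi$, and consider the
column vectors
\[Y_1=\frac{g_1(1,\eta)^\top}{q_1(\xi,\eta)},\qquad
Y_4=\frac{g_4(1,\eta')^\top}{q_4(\xi,\eta')}\]
and the row vectors
\[X_1=\frac{(1,\xi)g_1}{q_1(\xi,\eta)},\qquad
X_2=\frac{(1,\xi')g_2}{q_2(\xi',\eta)}.\]
We have $(1,\xi)Y_i=1$, and the second entry of $Y_i$ is $\pl_\xi\log q_i$. Thus
$Y_4=Y_1-u(-\xi,1)^\top$, and in the same way $X_2=X_1-v(-\eta,1)$. With
$M=g_4g_3^{-1}g_2$ we have $q_3/(q_2q_4)=X_2M^{-1}Y_4$. It follows that
$e^\Phi=\Pi(z;\nabla_z\Phi)$, where
\[\Pi(z;u,v):=q_1(z)\big(X_1-v(-\eta,1)\big)M^{-1}\big(Y_1-u(-\xi,1)^\top\big)\]
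no longer involves $z'$. This is affine in $u$ and in $v$. Since $\det M=1$, the
coefficient of $uv$ is $q_1(z)q_M(z)$. Also $\|M\|\lesssim Z^{3/2}$, so the first
derivatives of $\Pi$ are $O(Z^2)$ for $z\in[-2,2]^2$ and bounded $u,v$. By
\eqref{active},
\begin{equation}\label{closing}
\nu\in\Omega_{k,t}\ \Longrightarrow\ \Pi(z_k;-\nu/2t)-1=O(Z^2\theta).
\end{equation}

\emph{Step 3: proof of \eqref{goal}.} An affine function with a coefficient of
modulus $m$ is smaller than $\eps$ in modulus on a subset of $[-2,2]$ of measure
$O(\eps/m)$. Some entry of $M$ has modulus at least $\frac12$. Using this fact in
$\xi$ and then in $\eta$, we find that
$\{z\in[-2,2]^2;\ |q_M(z)|\leq\eps\}$ has measure $O(\eps\log(1/\eps))$ for small
$\eps$. If $|q_M(z_k)|\leq\rho^{23}$ then $|q_M|\leq2\rho^{23}$ on $Q_k$. As $f$ is
bounded, these values of $k$ contribute $O(\rho^{22})$ to \eqref{goal}.

The Fourier transform of $b\otimes p$ is supported in
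$\{|\nu_1|,|\nu_2|\geq T\rho\}$, and $\theta T\rho$ is a positive power of $x$.
Hence the region $\min(|\nu_1|,|\nu_2|)\leq T\rho/2$ contributes $O(x^{-\infty})$.

For all other $k$ and $\nu$, the left side of the equality in \eqref{closing} is a
quadratic polynomial in $T/t$ whose leading coefficient has modulus
\[|q_1(z_k)q_M(z_k)\nu_1\nu_2|/4T^2\gtrsim Z^{1/2}\rho^{25}.\]
A quadratic polynomial with leading coefficient $c$ is $O(\eps)$ only on a set of
measure $O((\eps/|c|)^{1/2})$. By \eqref{rangeZ} we obtain
\[\big\langle1_{\Omega_{k,t}}(\nu)\big\rangle\lesssim(Z^{3/2}\theta\rho^{-25})^{1/2}\leq\rho^{23}.\]
Since $\sum_k\|f_k\|_{L^2}^2\lesssim1$, this proves \eqref{goal}.
\qed\\

We now cover $[-\frac14,\frac14]$ by $O(1/\rho)$ disjoint intervals of length
$\rho$, denoted by $I$ or $J$. Let $b_I$ and $p_J$ be the characteristic functions
of the $1/T$-neighbourhoods of
\[\{g^-;\ g\in\mc{G}_1,\ g^+\in I\}\quad\textrm{and}\quad
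\{g^+;\ g\in\mc{G}_3,\ g^-\in J\}\]
respectively. They do not depend on $t$.

\begin{lem}\label{schatten}
The function $\Sigma(t):=\sum_{I,J}\|b_IKp_J\|_4^4$ satisfies
$\langle\Sigma\rangle\lesssim\rho Z^2/T$.
\end{lem}
\textsl{Proof}: take a Schwartz function $w$ with $\hat w=1$ on $[-1,1]$. Let
$b_I^\flat$ be the convolution of $b_I$ with $T\rho\,w(T\rho\,\cdot)$, and
$b_I^\sharp=b_I-b_I^\flat$. By \eqref{sep2}, the support of $b_I$ consists of
intervals of length $2/T$ whose centres are $1/(T\rho)$ apart. By \eqref{sep1},
$\sum_Ib_I\lesssim1$. So we have the pointwise bounds
\begin{equation}\label{flat}
b_I^\flat\lesssim\rho,\qquad\sum_I\big(|b_I^\flat|+|b_I^\sharp|\big)\lesssim1.
\end{equation}
The same holds for $p_J$. We expand
\[\|b_IKp_J\|_4^4=\tra(b_IKp_JK^*b_IKp_JK^*)\]
into $16$ terms. Consider a term with a factor $\flat$, say the first one; the other
positions are treated in the same way. Calling the other three factors
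$p_J',b_I',p_J''$, we bound this term by
\[\|K^*b_I^\flat K\|\ \big\||b_I'|^{1/2}Kp_J'\big\|_2\ \big\||b_I'|^{1/2}Kp_J''\big\|_2.\]
Hilbert--Schmidt norms are $L^2$ norms of kernels. So by the Cauchy--Schwarz
inequality, \eqref{flat} and Lemma \ref{norms}, the sum over $I,J$ is
\[O(\rho\|K\|^2\|K\|_2^2)=O(\rho Z^2/T).\]

In the term with four factors $\sharp$ we expand each $K$ by \eqref{defK} and apply
Lemma \ref{gain}. There are $O(\rho^{-2}Z^4)$ choices of $I,J,g_1,\dots,g_4$. The
total is $O(\rho^9Z^5/T)$, and $\rho^9Z^3\leq\rho$ by \eqref{rangeZ}.
\qed\\

\subsection{Proof of Proposition \ref{core}}
We first write the sum as a superposition of traces. For $k=1,3$ and
$m_k:=(\tilde g_k)_{11}$, the matrix $\tilde g_k$ is the value at $\eps=1/T$ of
\[A_k^\eps:=m_k(1,g_k^+)^\top(1,g_k^-)+\eps\,m_k^{-1}{\rm diag}(0,1).\]
Introduce four variables $y_1^\pm,y_3^\pm\in[-1,1]$, put
$\xi_k=g_k^++\eps y_k^+$ and $\eta_k=g_k^-+\eps y_k^-$, and let
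\[\Theta:=\log\Lambda(A_1^\eps\tilde g_2A_3^\eps\tilde g_4)
-\log\big(m_1m_3\,q_{\tilde g_2}(\eta_1,\xi_3)\,q_{\tilde g_4}(\eta_3,\xi_1)\big).\]
This is a smooth function of $\eps$ and of the parameters
$(m_k,g_k^\pm,y_k^\pm)_{k=1,3}$, $\tilde g_2$, $\tilde g_4$. At $\eps=0$ the
product has rank one, so $\Lambda$ is its trace and $\Theta=0$. Consequently, for
$\eps=1/T$ and $t\in[T,2T]$, the function $We^{2it\Theta}$ has uniformly bounded
derivatives in the parameters, and
\[W\Lambda(g_1g_2g_3g_4)^{2it}=We^{2it\Theta}
\big((g_1)_{11}(g_3)_{11}\,q_{g_2}(\eta_1,\xi_3)\,q_{g_4}(\eta_3,\xi_1)\big)^{2it}.\]
We multiply $We^{2it\Theta}$ by a fixed cutoff in the parameters and expand it in a
Fourier series. The coefficients depend on $t$, but are dominated by a fixed
summable sequence. Each exponential is a product of four unimodular functions
independent of $t$, one for each $g_k$, the first and third also depending on
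$y_1^\pm$ and $y_3^\pm$.

The left side of the last identity does not depend on the $y_k^\pm$, so we may
average over them in $[-1,1]^4$. For each exponential, the sum over the $g_k$ then
becomes $\tra(D_1KD_3K')$. Here $K,K'$ are as in \eqref{defK}, and $D_k$ has a
kernel
\[D_k(\xi,\eta)=\frac{T^2}{4}\sum_{g\in\mc{G}_k}e_g(t,\xi,\eta)\,
1_{|\xi-g^+|\leq1/T}\,1_{|\eta-g^-|\leq1/T},\qquad|e_g|=1.\]
By Minkowski's inequality it is enough to bound one such trace in $L^2([T,2T])$.

Split $D_1=\sum_ID_{1,I}$ according to the interval containing $g^+$, and
$D_3=\sum_JD_{3,J}$ according to the interval containing $g^-$. By \eqref{sep1} and
Schur's test, all these pieces have norm $O(T)$. If $I^*$ and $J^*$ are the
concentric intervals of length $3\rho$, then
\[D_{1,I}=1_{I^*}D_{1,I}b_I,\qquad D_{3,J}=p_JD_{3,J}1_{J^*}.\]
H\"older's inequality in the Schatten classes, Lemma \ref{norms}, and H\"older's
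inequality over the $O(\rho^{-2})$ pairs $(I,J)$ give
\begin{align*}
|\tra(D_1KD_3K')|&\lesssim T^2\sum_{I,J}\|b_IKp_J\|_4\,\|1_{J^*}K'1_{I^*}\|_{4/3}\\
&\lesssim T^2\cdot T^{3/4}\rho^{5/2}\cdot\rho^{-3/2}\,\Sigma(t)^{1/4}.
\end{align*}
By Lemma \ref{schatten} and the relation $x=T^3\rho^2Z$,
\[\frac1T\int_T^{2T}|\tra(D_1KD_3K')|^4dt\lesssim T^{10}\rho^5Z^2=\rho\,x^2T^4.\]
The proposition follows by the Cauchy--Schwarz inequality.
\qed\\

\subsection{Proof of Theorem \ref{expsum}}
Write $S=S'+S''$ according to the splitting $\mu=\mu'+\mu''$. By Lemma \ref{split},
for each $h$ the sum defining $S'$ is made of $O(H^4)$ sums to which Proposition
\ref{core} applies. Since $\mc{F}$ has finite volume,
\begin{equation}\label{good}
\int_T^{2T}|S'(t)|^2dt\lesssim H^8\rho^{1/2}xT^3.
\end{equation}
If $X$ is compact we take $H=1$. Then $S''=0$ and $\rho^{1/2}=x^{-1/1000}$, so the
proof is complete.

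If $X$ has cusps we take $H=\rho^{-1/17}$, and we estimate $S''$ by positivity. Let
\[n(u):=T\mu([u,u+1/T]),\qquad n''(u):=T\mu''([u,u+1/T])\leq n(u).\]
We claim that, for a large constant $C_0$ and all $B\geq C_0$,
\begin{equation}\label{weak}
|\{u;\ n(u)>Bx\}|\lesssim\frac{T^3}{xB^3}.
\end{equation}
Put $T'=C_0T/B$. If $T'<1$ the set is empty, because $\mu$ has mass $O(x)$.
Otherwise take $0\leq\phi\in C_0^\infty(\rr)$ with $\phi=1$ on $[-1,1]$, and let
$\phi_{T'}=T'\phi(T'\cdot)$. Where $n>Bx$ we have $\mu*\phi_{T'}\geq C_0x$, while
$\mu^0*\phi_{T'}\lesssim x$ everywhere. So $(\mu-\mu^0)*\phi_{T'}\geq x$ on this
set. By Lemma \ref{trace} and Plancherel's formula, the square of the $L^2$ norm of
this function is $O(xT'^3)$, and \eqref{weak} follows from Chebyshev's inequality.

Using Plancherel's formula again, then Lemma \ref{split} and \eqref{weak}, we get
\[\int_T^{2T}|S''|^2\lesssim\int n''^2
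\leq H^{1/2}x\int n''+\int_{n>H^{1/2}x}n^2\lesssim H^{-1/2}(x^2+xT^3).\]
We add this to \eqref{good} and note that
$H^8\rho^{1/2}=H^{-1/2}=\rho^{1/34}=x^{-1/17000}$.
\qed\\

\section{Mean square asymptotics for the counting functions}

We turn to Theorem \ref{pgt}. The main step is the bound
\begin{equation}\label{weighted}
\int_\rr\frac{|S(t)-S^0(t)|^2}{1+t^2}\,dt\lesssim x^{\frac43-\frac\kappa3}.
\end{equation}
Set $T_0=x^{(1-\kappa)/3}$ and $T_1=x^{(1+\kappa)/3}$. By Lemma \ref{trace}, the
range $|t|\leq T_0$ contributes $O(xT_0)$, which is acceptable. For $|t|\geq T_0$
the term $S^0$ is negligible. On $T_0\leq|t|\leq T_1$ we use Theorem \ref{expsum}
dyadically, together with $S(-t)=\overline{S(t)}$. This range contributes
\[O\big(x^{-\kappa}(x^2T_0^{-2}+xT_1)\big)=O\big(x^{\frac43-\frac\kappa3}\big).\]
The same estimates show that
\begin{equation}\label{pair}
\int_{-T_1}^{T_1}|S(t)|^2dt\lesssim x^2+xT_0^3+x^{-\kappa}(x^2\log x+xT_1^3)\lesssim x^2.
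\end{equation}
For higher frequencies we use the positivity of $\mu$. The function
$\Delta(t)=(1-|t|/T_1)_+$ has a non-negative Fourier transform. So for any real
$t_0$,
\[\int\Delta(t-t_0)|S(t)|^2dt=\iint\hat\Delta(u-v)e^{it_0(u-v)}d\mu(u)d\mu(v)
\leq\int\Delta(t)|S(t)|^2dt.\]
By \eqref{pair}, the integral of $|S|^2$ over any interval of length $T_1$ is
$O(x^2)$. Hence the range $|t|\geq T_1$ contributes
$O(x^2T_1^{-2})=O(x^{\frac43-\frac{2\kappa}3})$, and \eqref{weighted} is proved.

\bigskip
Now choose $\omega$ such that $\sum_{k\in\mathbb{Z}}\omega(u-k\eps_1)=1$. Let
$\mu_k,\mu_k^0$ be the measures attached to $L=k\eps_1$, and
\[E_k(u):=(\mu_k-\mu_k^0)((-\infty,u]).\]
For a fixed large $k_0$ we have $E(e^u)=\sum_{k\geq k_0}E_k(u)+O(1)$. The Fourier
transform of $E_k(u)-E_k(u-1)$ has modulus $|S(t)-S^0(t)|\,|1-e^{it}|/|t|$. So by
\eqref{weighted} this difference has $L^2$ norm
$O(e^{(\frac23-\frac\kappa6)k\eps_1})$.

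The function $E_k$ vanishes for $u\leq(k-1)\eps_1$. It therefore agrees with this
difference for $u\leq(k-1)\eps_1+1$, and it is constant for $u\geq(k+1)\eps_1$.
Consequently $E_k$ obeys the same $L^2$ bound on every interval of length $1$. On
$[\log Y,\log2Y]$ only the terms with $(k-1)\eps_1\leq\log2Y$ are present, and
summing a geometric series gives
\[\Big(\int_{\log Y}^{\log2Y}|E(e^u)|^2du\Big)^{1/2}\lesssim Y^{\frac23-\frac\kappa6}.\]
This is the first assertion of the theorem.

For the second one, note that
\[\int_1^x\frac{d\Psi(u)}{\log u}=\sum_{m\geq1}\frac1mN\Big(\frac{\log x}{m}\Big)
=N(\log x)+O(x^{1/2}).\]
Integrating by parts we obtain
\[N(\log x)-\sum_{\frac12<s_j\leq1}\li(x^{s_j})
=\frac{E(x)}{\log x}+\int_2^x\frac{E(u)}{u\log^2u}\,du+O(x^{1/2}).\]
The integral is $O(x^{\frac23-\frac\kappa6})$, by the first assertion and the
Cauchy--Schwarz inequality on dyadic intervals. By Chebyshev's inequality, the set
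of $\ell\in[k,k+1]$ such that $|E(e^\ell)|>\ell e^{(\frac23-\frac\kappa6)\ell}$ has
measure $O(k^{-2})$. The union of these sets has finite measure, and the stated
expansion of $N(\ell)$ holds outside it.
\qed\\

\end{document}
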